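\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}

\title[Stable Cusp Formation for Elastic Membranes]{Stable Cusp Formation from Small Data for a Quasilinear Hyperbolic System Modelling Elastic Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Notz's equation for a closed membrane moving under surface tension and the pressure of an enclosed gas. Shao conjectured that a small perturbation of the sphere can end in a singularity of cusp type. We prove that this happens for open sets of arbitrarily small smooth data, with no symmetry assumption. For these data, of size $\e$, the solution breaks down at time $T_*=s_*/\e+O(\e)$, where $s_*$ is determined by an ordinary differential equation. The density and the mean curvature blow up at a single point at the rate $(T_*-t)^{-1}$, the Lagrangian map and the normal stay regular, and the final surface is exactly of class $C^{1,1/3}$. The proof combines a weighted estimate for a degenerate Dirac operator with an energy estimate in which each derivative costs only the power $1/8$ of the maximal density.
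\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Equation and the Main Results}
This paper describes how a slightly perturbed spherical membrane can break down. Let $i_0:S^2\to\R^3$ be the unit sphere, and regard its area measure $\mu_0$ as a mass distribution. A motion is a family of embeddings $u(t,\cdot):S^2\to\R^3$, with outer unit normal $N$, mean curvature $H$, area measure $\mu$ and enclosed volume $V$. We put $J=d\mu/d\mu_0$, so that $1/J$ is the density. The equation of motion is
\begin{equation}\label{EQ}\tag{EQ}
\partial_t^2u+b\,\partial_tu=J(p-H)N,\qquad p=\frac{8\pi}{3V},\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The constant in $p$ makes the unit sphere, for which $H=2$, an equilibrium.

Notz \cite{Notz} introduced this model with $b=0$, and Shao \cite{Shao} added the damping $b\geq0$. Every smooth embedding $u_0$ and smooth $u_1$ launch a unique smooth solution on a short time interval (\cite{Notz}; see \cite[Appendix A]{Shao} for $b>0$). For data $\e$-close to the sphere and $b=0$, Notz obtained a lifespan of at least order $\log(1/\e)$, and Shao improved this to $\e^{-1/6}$. Shao also proved convergence to a sphere when $b>0$ is fixed and $\e$ is small. He then asked what ends the undamped motion, and conjectured a blow-up point of cusp type \cite[Section 1.5]{Shao}, by analogy with Alinhac's theorem \cite{Alinhac} for quasilinear wave equations in the plane. We show that such cusps do form, and that they are stable.

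Give the sphere a tangential velocity $\e X$, and let $b=\e b_0$ with $b_0\geq0$ fixed. The case $b_0=0$ is the undamped equation. Introduce
$$s=\e t,\qquad \T=\partial_s^2+b_0\partial_s .$$
In the slow time $s$ one expects the mass to slide on a rigid, massless unit sphere with a moving center $\bar a(s)$. That is, $u$ should be close to $\bar u=\bar a+\bar y$, where
\begin{equation}\label{LS}\tag{LS}
\T(\bar a+\bar y)=\bar A\bar y,\qquad |\bar y|=1,\qquad \int\bar A\bar y\,d\mu_0=0,\qquad
(\bar a,\bar a_s,\bar y,\bar y_s)|_{s=0}=(0,0,i_0,X).
\end{equation}
The constraints give
$$\bar A=\bar y\cdot\T\bar a-|\bar y_s|^2,\qquad \Big(\int\bar y\otimes\bar y\,d\mu_0\Big)\T\bar a=\int|\bar y_s|^2\bar y\,d\mu_0 .$$
So (\ref{LS}) is an ordinary differential equation, with no loss of derivatives, as long as the matrix $\int\bar y\otimes\bar y\,d\mu_0$ is invertible. Let $\bar J$ be the Jacobian of $\bar y(s,\cdot):S^2\to S^2$.

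We call a smooth tangent field $X$ \emph{admissible} if (\ref{LS}) has a smooth solution on an interval $[0,s_*]$ such that $\bar J$ is positive except at one point $(s_*,x_*)$, and at that point
\begin{equation}\label{adm}
\bar J=0,\qquad \bar J_s<0,\qquad D_x^2\bar J>0,\qquad \bar A\neq0 .
\end{equation}
The first three conditions are the usual non-degeneracy conditions for the first caustic of a pressureless flow.

\begin{theorem}\label{Thm}
Let $b_0\geq0$, let $X$ be admissible and let $r\geq4$ be an integer. There are $L\in\mathbb N$, $\e_0>0$ and smooth data
$$u_0^\e=i_0+O(\e^2),\qquad u_1^\e=\e X+O(\e^3)\qquad\text{(in every }C^l\text{ norm)}$$
with the following property. Let $0<\e<\e_0$ and $b=\e b_0$, and let $(u_0,u_1)$ be any smooth data with
\begin{equation}\label{ball}
\|u_0-u_0^\e\|_{C^L}+\|u_1-u_1^\e\|_{C^L}\leq\e^L .
\end{equation}
Then the solution of (\ref{EQ}) satisfies the following.
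\begin{enumerate}
\item Its maximal time of existence is $T_*=s_*/\e+O(\e)$, and $u(t,\cdot)$ is an embedding for $t<T_*$.
\item The functions $u,N,J$ extend to $C^r$ functions on $[0,T_*]\times S^2$. In the variables $(s,x)$ they differ from $\bar u,\bar y,\bar J$ by $O(\e^2)$ in $C^r$. The function $J$ vanishes at exactly one point $(T_*,x_\e)$, and there $\partial_tJ<0$ and $D_x^2J>0$.
\item With $\bar J_s$ and $\bar A$ evaluated at $(s_*,x_*)$,
$$\lim_{t\to T_*}(T_*-t)\max\frac1J=\frac{1+O(\e^2)}{\e|\bar J_s|},\qquad
\lim_{t\to T_*}(T_*-t)\max|H|=\e\,\frac{|\bar A|}{|\bar J_s|}\,\big(1+O(\e^2)\big).$$
\item The map $u(T_*,\cdot)$ is a homeomorphism onto a closed surface of class $C^{1,1/3}$. This surface is $C^r$ away from $u(T_*,x_\e)$, and near that point it is not of class $C^{1,\sigma}$ for any $\sigma>1/3$.
\end{enumerate}
\end{theorem}

Admissible fields are easy to find. Put $\varsigma(s)=\int_0^se^{-b_0s'}ds'$.

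\begin{proposition}\label{PropAdm}
Admissibility is an open condition in the $C^3$ topology. Let $X_0\in C_c^\infty(\R^2;\R^2)$ be such that $\det(I+\varsigma(s)\,dX_0)$ first vanishes at a single point. Suppose that there its $s$-derivative is negative, its Hessian in $x$ is positive, and $X_0\neq0$. Then the field $\lambda X_0(x/\lambda)$, in normal coordinates on $S^2$, is admissible for small $\lambda>0$.
\end{proposition}

For example, one may take $X_0=(f,0)$, where $\partial_1f$ has a unique and non-degenerate global minimum, smaller than $-b_0$, at a point where $f\neq0$.

\begin{remark}
Part (2) says that the map sending $(t,x)$ to $t$ and the angular position of the particle $x$ has a Whitney cusp at $(T_*,x_\e)$. This is the geometric blow-up of cusp type in the sense of \cite{Alinhac}.
\end{remark}

\begin{remark}
The set (\ref{ball}) has non-empty interior and carries no symmetry, but its data are prepared: they excite almost no fast normal vibration. We make no claim about data whose normal vibration has amplitude comparable to $\e$, and we do not claim that every $X\neq0$ produces a caustic.
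\end{remark}

\subsection{Idea of the Proof}
Constant tension does not resist tangential compression, so mass can focus as in a pressureless gas. The difficulty is that the normal vibrations obey a wave equation whose coefficients degenerate at the focus, and the two motions are coupled at top order. Near the focus the wave equation is modelled by
$$\e^2\phi_{ss}=\partial_1(J^{-1}\partial_1\phi)+\partial_2(J\partial_2\phi),\qquad J=\delta+|x|^2,\qquad\delta=s_*-s .$$
A direct energy estimate loses a factor $\delta^{-1}$ with each derivative. One integration in time gains exactly this much, so no bound follows.

The improvement comes from a change of viewpoint. For an observer at rest relative to the focus, the frequency of a wave increases only where the density \emph{decreases}. In the model, the logarithmic rate of that decrease at a fixed position is
$$\frac{2x_1^2-J}{J^2}\leq\frac{J-2\delta}{J^2}\leq\frac1{8\delta}.$$
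We pass to this observer with a multiplier of Morawetz type \cite{Morawetz}. The resulting change in the energy is small because the collapse is slow. Thus $k$ derivatives cost only $\delta^{-k/8-C}$. Integrating in time leaves $7k/8-C$ bounded derivatives, which is more than the $k/2+C$ needed for the nonlinear terms.

We also need elliptic estimates that are uniform up to the singular time. For this we write (\ref{EQ}) in terms of the quaternionic Dirac operator of the surface \cite{KPP}, and observe that $J$, as a function on the surface, is uniformly a Muckenhoupt $A_2$ weight.

\subsection{Outline of the Paper}
Section 2 introduces the unknowns and the geometry of the collapse. Section 3 contains the elliptic estimates and Section 4 the energy estimate. Theorem \ref{Thm} is proved in Section 5. Appendix A constructs the data $(u_0^\e,u_1^\e)$, and Appendix B proves Proposition \ref{PropAdm}.

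\subsection{Comparison with other Blow-up Problems}
LeFloch and Smoczyk \cite{LS} gave blow-up criteria for a different hyperbolic mean curvature flow, without inner pressure. In the shock formation theorems of Alinhac \cite{Alinhac}, Christodoulou \cite{Chr} and Shkoller and Vicol \cite{SV}, the characteristics of the wave equation itself focus. Here the particle paths focus, and waves keep crossing the collapsing region. Blow-up profiles for a pressureless fluid coupled to an elliptic equation were obtained by Bae, Kim and Kwon \cite{BKK} in one space dimension.

Several devices are borrowed. Letting the highest energies grow and recovering boundedness at lower order is Christodoulou's descent scheme. Preparing data by bounding slow time derivatives is due to Kreiss \cite{Kreiss}, and (\ref{LS}) is a constrained limit in the sense of Rubin and Ungar \cite{RU}. The quantity $\psi$ in Section 4 is a good unknown in the sense of Alinhac. Commuting with at least one time derivative, to avoid a loss of regularity, comes from \cite{Notz}. The stability of the sphere enters in Lemma \ref{coer}, as it does in \cite{Shao}.

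\section{Functional Settings}
\subsection{Notation}
From now on the time variable is $s$, and (\ref{EQ}) reads
\begin{equation}\label{slow}
\T u=AN,\qquad \e^2A=J(p-H).
\end{equation}
We write $\nabla$, $\dv$ and $\top$ for the gradient, divergence and tangential projection of the surface $\Sigma=u(s,S^2)$. For an $\R^3$-valued $f$ we set $\dv f=\dv\top f+H\,N\cdot f$, so that $J_s=J\dv u_s$. The differential $d$ acts in $x$ and is measured with the round metric. Since $du$ will be bounded,
$$|df|\lesssim|\nabla f|\lesssim J^{-1}|df| .$$

Identify $\R^3$ with the imaginary quaternions, and define $\{f,g\}$ by $df\wedge dg=\{f,g\}\,d\mu_0$. Suppose $f,g$ are $\R^3$-valued and $d\mu_0=dx_1dx_2$. Then the real part of $\{f,g\}$ vanishes exactly when the form $g\cdot df$ is closed, and the imaginary part is
$$B(f,g)=\partial_1f\times\partial_2g-\partial_2f\times\partial_1g .$$
We have
\begin{equation}\label{Bid}
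B(u,u)=2JN,\qquad B(u,N)=JHN,\qquad N\cdot B(u,f)=J\dv f .
\end{equation}
Integration by parts shows that $\int f\cdot B(g,h)\,d\mu_0$ is symmetric in $f,g,h$. In particular $B(g,h)$ has mean zero.

Let $\Omega_1,\Omega_2,\Omega_3$ be the rotation fields of $S^2$. A \emph{word} $\beta$ is a finite sequence of letters from $\{\partial_s,\Omega_1,\Omega_2,\Omega_3\}$, and $\partial^\beta$ is their composition. The letters commute with $d$ and with $\int\cdot\,d\mu_0$, and they obey the Leibniz rule for $\{\cdot,\cdot\}$ and $B$. At a fixed time we put
$$\|f\|=\|f\|_{L^2(\mu_0)},\qquad \|f\|_l=\sum_{|\beta|\leq l}\|\partial^\beta f\|,\qquad \|f\|_{-1}=0 .$$
These norms include time derivatives.

Fix a multiple $k$ of $8$ with $k\geq\max(32,2r)$, and let $n=k/2+3$. Implicit constants depend only on $X,b_0,k$, and $\e$ is small in terms of these. We shall use the following \emph{product rule} without comment. If all factors of a product are bounded in $\|\cdot\|_n$, and at most $k+2$ derivatives are distributed among them, then every factor except the most differentiated one is bounded pointwise. This follows from $\|f\|_{L^\infty}\lesssim\|f\|_2$.

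\subsection{The Unknowns}
The matrix $\int\bar y\otimes\bar y\,d\mu_0$ is positive definite on $[0,s_*]$, so $\bar u$ extends to an interval $[0,s_2]$ with $s_2>s_*$. Suppose $u$ is uniformly close to $\bar u$. By the implicit function theorem there is a unique $a(s)$ near $\bar a(s)$ with
$$\int(|u-a|^2-1)(u-a)\,d\mu_0=0 .$$
It is a smooth function of the moments of $u$ of order at most three. Define
$$y=u-a,\qquad Q=\frac{y-N}{\e^2},\qquad \zeta=\frac{|y|^2-1}{2\e^2},\qquad P=\frac{p-2}{\e^2}.$$

In Sections 2--4, $u$ is a smooth solution of (\ref{slow}) on an interval $[0,S)$, with $S\leq s_2$, that satisfies the bootstrap assumption
\begin{equation}\label{B}\tag{B}
J>0,\qquad \|u-\bar u\|_{n+3}\leq\e,\qquad \|Q\|_n+\|P\|_n\leq\e^{-1}.
\end{equation}
We also assume that
\begin{equation}\label{I}\tag{I}
\|u-\bar u\|_{k+2}\lesssim\e^2,\qquad \|Q\|_{k+2}+\|P\|_{k+2}\lesssim1\qquad\text{at }s=0 .
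\end{equation}
Appendix A deduces (\ref{I}) from (\ref{ball}).

By (\ref{B}), $|N-y|\lesssim\e$. Hence $z=y/|y|$ is a local diffeomorphism of $S^2$, and so a diffeomorphism. The surface $\Sigma$ is a radial graph about $a$, and it is $O(\e)$-close to the unit sphere in $C^1$.

From $N\cdot du=0$, $|N|=1$ and the choice of $a$ we get
\begin{equation}\label{zeta}
d\zeta=Q\cdot du,\qquad \zeta=y\cdot Q-\tfrac12\e^2|Q|^2,\qquad\int\zeta y\,d\mu_0=0 .
\end{equation}
By (\ref{Bid}), and because $Q\cdot du$ and $y\cdot du$ are closed, (\ref{slow}) becomes
\begin{equation}\label{dirac}
\T u=B(u,Q)+PJN=\{u,R\},\qquad R=Q+\tfrac12Py .
\end{equation}
Finally, $3V=\int y\cdot N\,d\mu$ and $4\pi=\int|y|^{-3}y\cdot N\,d\mu$. Therefore $V=\frac{4\pi}3+\e^2Z$, where
\begin{equation}\label{vol}
Z=\int\frac{1-(1+2\e^2\zeta)^{-3/2}}{6\e^2}\;y\cdot B(u,u)\,d\mu_0,\qquad\text{and}\qquad P=-\frac{2Z}{\frac{4\pi}3+\e^2Z}.
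\end{equation}

\subsection{Function Theoretic Lemmas}\label{geo}
Let $\delta(s)=\min J(s,\cdot)$, a Lipschitz function. By (\ref{B}), $J=\frac12N\cdot B(u,u)$ is $O(\e)$-close to $\bar J$ in $C^3$.

Since $\bar J_s\neq0$ at $(s_*,x_*)$, the differential $d\bar y$ does not vanish there. Choose area-preserving coordinates in which $\partial_2\bar y(s_*,x_*)\neq0$. Near this point set
$$e_2=\frac{\partial_2u}{|\partial_2u|},\qquad e_1=e_2\times N,\qquad Y=|\partial_2u|\,\partial_1-(e_2\cdot\partial_1u)\,\partial_2 .$$
Then $Yu=Je_1$. Thus $\nabla_{e_1}=J^{-1}Y$, while $\nabla_{e_2}=|\partial_2u|^{-1}\partial_2$ is regular.

Fix a small coordinate disc $U$ about $x_*$, and then take $s_1<s_*<s_2$ close to $s_*$. By (\ref{adm}) we can arrange the following, with $c>0$ independent of $\e$.
\begin{itemize}
\item On $[s_1,S)\times U$ we have $J_s\leq-c$, $D_x^2J\geq c$ and $Y^2J\geq c$, and $\partial_2z$ stays close to a fixed non-zero vector.
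\item For $s\geq s_1$, the minimum of $J$ is attained at a single point $x(s)$, interior to $U$.
\item There is a fixed cut-off $0\leq\chi\leq1$, supported in $(s_1,s_2]\times U$, with $J\geq c$ outside the interior of $\{\chi=1\}$.
\item $\bar J(s_2,x_*)<0$, so that $S<s_2$.
\end{itemize}
Consequently $\delta\simeq1$ for $s\leq s_1$, and
\begin{equation}\label{quad}
J\simeq\delta+\operatorname{dist}(x,x(s))^2,\qquad \delta'=J_s(s,x(s))\leq-c\qquad\text{for }s\geq s_1 .
\end{equation}
It follows that, for $0\leq s'\leq s<S$,
\begin{equation}\label{mono}
|dJ|\lesssim J^{1/2},\qquad J(s,\cdot)\lesssim J(s',\cdot),\qquad \delta(s)+s-s'\lesssim\delta(s').
\end{equation}

\begin{lemma}\label{unc}
For every smooth $f$,
\begin{equation}\label{U1}
\|f\|^2\lesssim\|J^{1/2}f\|\,\big(\|J\nabla f\|+\|f\|\big).
\end{equation}
Moreover, for every $\eta>0$, and with $\bar f$ the mean of $f$ with respect to $\mu$,
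\begin{equation}\label{U2}
\|f\|\leq\eta\|J\nabla f\|+C_\eta\|Jf\|,\qquad \|f-\bar f\|\lesssim\|J\nabla f\| .
\end{equation}
\end{lemma}
\begin{proof}
Integrate $\int\chi|f|^2\,Y(YJ)\,d\mu_0$ by parts, and use $|YJ|\lesssim J^{1/2}$ and $|Yf|\leq J|\nabla f|$. This bounds $\int\chi|f|^2d\mu_0$ by the right side of (\ref{U1}). Where $\chi\neq1$ we have $J\geq c$, so (\ref{U1}) follows.

The first inequality in (\ref{U2}) follows from (\ref{U1}), $\|J^{1/2}f\|^2\leq\|f\|\|Jf\|$ and Young's inequality. For the second, combine the first with the Sobolev--Poincar\'e inequality on $\Sigma$:
$$\|J^{1/2}(f-\bar f)\|=\|f-\bar f\|_{L^2(\mu)}\lesssim\|\nabla f\|_{L^1(\mu)}\lesssim\|J\nabla f\| .\qedhere$$
\end{proof}

The next lemma provides the multiplier. It is the source of the exponent $1/8$.

\begin{lemma}\label{mult}
There is a vector field $\Xi$ tangent to $\Sigma$ such that, pointwise,
$$|\Xi|\lesssim J^{1/2},\qquad|\Xi_s|\lesssim1,\qquad|\nabla(u_s-\Xi)|\lesssim\delta^{-1/2},$$
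$$\Theta:=\dv\Xi-\nabla_\Xi\log J\leq\frac{(-\delta')_+}{8\delta}+C\delta^{-1/2}.$$
\end{lemma}
\begin{proof}
Take
$$\Xi=\chi\,\frac{YJ}{Y^2J}\,\top Yu_s .$$
The first two bounds are clear. Where $J\geq c$ everything is bounded, so we may assume $\chi\equiv1$ nearby.

Since $|YJ|\lesssim J^{1/2}$, we have $Y\Xi=\top Yu_s+O(J^{1/2})$. Also $N\cdot Yu_s=-N_s\cdot Yu=O(J)$. Hence $|\nabla(u_s-\Xi)|\lesssim J^{-1/2}$, and in particular $\dv\Xi=J_s/J+O(J^{-1/2})$.

Next, $J_s=J\dv u_s=e_1\cdot Yu_s+O(J)$. Therefore
$$\nabla_\Xi\log J=(\Xi\cdot e_1)\frac{YJ}{J^2}+O(1)=\frac{J_s\,(YJ)^2}{J^2\,Y^2J}+O(1).$$
By (\ref{quad}), $J_s=\delta'+O(J^{1/2})$. We obtain
$$\Theta=\frac{-\delta'}{J^2}\Big(\frac{(YJ)^2}{Y^2J}-J\Big)+O(J^{-1/2}).$$

Let $\mathsf H$ be the Hessian of $J$ at $x(s)$, and let $\xi=x-x(s)$. By Taylor's formula,
$$YJ=\mathsf H(Y,\xi)+O(|\xi|^2),\quad Y^2J=\mathsf H(Y,Y)+O(|\xi|),\quad J-\delta=\tfrac12\mathsf H(\xi,\xi)+O(|\xi|^3).$$
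The Cauchy--Schwarz inequality for $\mathsf H$ gives $(YJ)^2/Y^2J\leq2(J-\delta)+O(J^{3/2})$. To conclude, note that $(J-2\delta)/J^2\leq1/(8\delta)$ for all $J>0$.
\end{proof}

\section{A Priori Estimate I: Elliptic Operators}\label{Sec3}
In this section and the next, $f=O(m)$ means $\|f\|\lesssim m$.

\subsection{Spectral Properties}
\begin{lemma}\label{coer}
For every scalar function $f$,
$$\int(|\nabla f|^2-2f^2)\,d\mu+\frac3{2\pi}\Big(\int f\,d\mu\Big)^2\geq c\int(|\nabla f|^2+f^2)\,d\mu-C\Big|\int fy\,d\mu_0\Big|^2 .$$
\end{lemma}
\begin{proof}
Transplant $f$ to the round sphere by $z$. This changes the left side by $O(\e)\|f\|_{H^1(\Sigma)}^2$. On the round sphere the form has the eigenvalue $4$ on constants and $l(l+1)-2$ on harmonics of degree $l\geq1$. So if $f=v\cdot z+f'$, with $v\in\R^3$ and $f'$ orthogonal to the harmonics of degree one, the form controls $\|f'\|_{H^1(\Sigma)}^2$.

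The matrix $\int y\otimes z\,d\mu_0$ is uniformly invertible, so $|v|\lesssim|\int fy\,d\mu_0|+\|f'\|$. Finally $\|f'\|\lesssim\|f'\|_{H^1(\Sigma)}$ by (\ref{U2}).
\end{proof}

\subsection{Weighted Estimate for the Dirac Operator}
We use the theorem of Coifman and Fefferman \cite{CF} in the following form. A classical pseudodifferential operator of order zero on $S^2$, being a Calder\'on--Zygmund operator in charts, is bounded on $L^2(\omega)$ for every $A_2$ weight $\omega$. Its norm is controlled by the $A_2$ constant of $\omega$, which is the supremum over discs of the average of $\omega$ times the average of $\omega^{-1}$.

\begin{lemma}\label{Dirac}
For every quaternion-valued $f$, we have $\|J\nabla f\|\lesssim\|\{u,f\}\|$.
\end{lemma}
\begin{proof}
We first show that $\omega=J\circ z^{-1}$ has a bounded $A_2$ constant. By (\ref{mono}),
$$|\nabla J^{3/2}|\lesssim J^{-1/2}|dJ|\lesssim1,$$
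so $\omega^{3/2}$ is uniformly Lipschitz. For a disc $D$ of radius $\rho$ we have $\int_D\omega^{-1}\simeq\mu_0(z^{-1}D)$, so only small $\rho$ matter.

If $\inf_D\omega^{3/2}\geq\rho$, then $\omega$ is comparable to a constant on $D$. Otherwise $\omega\lesssim\rho^{2/3}$ on $D$. By (\ref{quad}), $z^{-1}D$ then lies within distance $C\rho^{1/3}$ of $x(s)$. It meets each line $x_1=\text{const}$ in a set of length $O(\rho)$, because $\partial_2z$ is close to a fixed non-zero vector. So $\mu_0(z^{-1}D)\lesssim\rho^{4/3}$, and the average of $\omega^{-1}$ over $D$ is $O(\rho^{-2/3})$. This proves the claim.

On the round sphere let $\mathcal Df=\{i_0,f\}=e_1\nabla_{e_2}f-e_2\nabla_{e_1}f$, where $e_1,e_2$ is any oriented orthonormal frame. This operator is elliptic, and
$$|\mathcal Df|^2=|\nabla f|^2+2\langle\nabla_{e_2}f,i_0\nabla_{e_1}f\rangle .$$
Integration by parts gives $\|\mathcal Df\|^2=\|\nabla f\|^2+\int\langle f,\mathcal Df\rangle$. So the kernel of $\mathcal D$ consists of the constants, and $\nabla f$ is obtained from $\mathcal Df$ by an operator of order zero. Hence $\|\nabla f\|_{L^2(\omega)}\lesssim\|\mathcal Df\|_{L^2(\omega)}$.

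Since $\Sigma$ is a radial graph with slope $O(\e)$, the operator $J^{-1}\{u,\cdot\}$, transplanted by $z$, differs from $\mathcal D$ pointwise by $O(\e)|\nabla f|$. Absorbing this difference gives
$$\int|\nabla f|^2J\,d\mu\lesssim\int|J^{-1}\{u,f\}|^2J\,d\mu,$$
which is the assertion.
\end{proof}

\begin{proposition}\label{ell}
We have $\|Q\|_n+\|P\|_n\lesssim1$. For $0\leq l\leq k-1$,
\begin{equation}\label{ellest}
\|Q\|_l+\|P\|_l+\sum_{|\beta|\leq l}\|J\nabla\partial^\beta Q\|\lesssim\mathcal R:=1+\|\T u\|_l+\|u\|_{l+1}.
\end{equation}
\end{proposition}
\begin{proof}
We use induction on $l$. For $l\leq n$, all the derivatives of $u$ that occur are bounded pointwise by (\ref{B}). The terms nonlinear in $Q$ carry a factor $\e^2$, and $\e^2\|Q\|_n^2\leq1$. So the argument below applies, and the case $l=n$ gives the first assertion. After that the product rule is available for larger $l$.

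Put $\ell_l=1+\|Q\|_{l-1}+\|u\|_l$. Differentiating (\ref{zeta}) and (\ref{vol}) gives, for $|\beta|=l\leq k$,
\begin{equation}\label{low}
\begin{gathered}
\partial^\beta\zeta=N\cdot\partial^\beta Q+O(\ell_l),\qquad\int(\partial^\beta\zeta)\,y\,d\mu_0=O(\ell_l),\\
\partial^\beta P=-\frac3{2\pi}\int\partial^\beta\zeta\,d\mu+O\big(\e\|\partial^\beta\zeta\|+\ell_l+\|d\partial^\beta u\|\big).
\end{gathered}
\end{equation}
The constant in front of $\e\|\partial^\beta\zeta\|$ does not depend on $l$. By the induction hypothesis, $\ell_l+\|P\|_{l-1}\lesssim\mathcal R$.

Let $G_l=\sum_{|\beta|\leq l}\|J\nabla\partial^\beta R\|$ and $G_{-1}=0$. Differentiate (\ref{dirac}) and apply Lemma \ref{Dirac}:
$$G_l\lesssim\mathcal R+\sum_{|\beta|\leq l-1}\sum_i\|\Omega_i\partial^\beta R\| .$$
By (\ref{U2}) and $|\Omega_if|\lesssim|\nabla f|$, the last sum is at most $\eta G_l+C_\eta G_{l-1}$, with $\eta$ as small as we wish. Thus $G_l\lesssim\mathcal R$.

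By the second inequality in (\ref{U2}), there is a constant vector $v$ with
$$\partial^\beta Q=v-\tfrac12(\partial^\beta P)\,y+O(\mathcal R).$$
Insert this into (\ref{low}), and use $\int N\,d\mu=0$ and $\int y\cdot N\,d\mu=4\pi+O(\e)$. We get
$$\partial^\beta P=3\,\partial^\beta P+O\big(\e|v|+\e|\partial^\beta P|+\mathcal R\big),\qquad|v|\lesssim|\partial^\beta P|+\mathcal R .$$
Hence $|v|+|\partial^\beta P|\lesssim\mathcal R$, and (\ref{ellest}) follows.
\end{proof}

\section{A Priori Estimate II: the Top Order Energy}\label{Sec4}
\begin{proposition}\label{top}
Assume (\ref{B}) and (\ref{I}), and let $\nu=k/8+3/2$.
\begin{enumerate}
\item[(A)] On $[0,S)$ we have $\|u\|_k+\|Q\|_{k-1}\lesssim\delta^{-\nu}$.
\item[(B)] If $\inf\delta>0$, then every derivative of $u$ is bounded on $[0,S)\times S^2$.
\end{enumerate}
\end{proposition}

\subsection{Lower Order Terms}
Fix $S'<S$ and a parameter $\Lambda\geq1$. No implicit constant depends on either. On $[0,S']$ define
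$$F=\|u_{ss}\|_{k-1}+\delta^{1/2}\|u_s\|_k+\e\sum_{|\beta|\leq k-1}\|J^{1/2}\partial^\beta Q_s\|,$$
$$M=\Lambda+\sup_{[0,S']}\delta^\nu e^{-\Lambda s}F,\qquad m=M\delta^{-\nu}e^{\Lambda s},$$
$$\tau=\min(\delta,\Lambda^{-1}),\qquad\gamma=\sup_{[0,S']}\big(\tau^{1/2}+(\e\tau/\delta)^{1/2}\big).$$
Then $F\leq m$, and our goal is to improve this to $F\leq m/2$.

By the last inequality in (\ref{mono}), for $\sigma>1$ and $\Lambda'\geq\Lambda$,
\begin{equation}\label{int}
\int_0^s\delta(s')^{-\sigma}e^{\Lambda's'}ds'\lesssim_\sigma\tau\,\delta(s)^{-\sigma}e^{\Lambda's}.
\end{equation}
Also $1\lesssim\tau m$, because $M\geq\Lambda$. Hence, for $\sigma\geq0$,
\begin{equation}\label{int2}
f(0)=O(1)\ \text{ and }\ f_s=O(\delta^{-\sigma}m)\qquad\Longrightarrow\qquad f=O(\tau\delta^{-\sigma}m).
\end{equation}

\begin{lemma}\label{lot}
Let $\ell=1+\|Q\|_{k-1}+\|u\|_k$. Then
\begin{align}
\|u\|_k+\|y\|_k+\|N\|_{k-1}+\|A\|_{k-2}&\lesssim\tau^{1/2}m,\label{l1}\\
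\ell+\|P\|_{k-1}+\|A\|_{k-1}+|\partial_s^{k+1}a|&\lesssim m,\qquad\qquad\e\ell\lesssim(\e\tau)^{1/2}m,\label{l2}\\
\|y_s\|_k+\|N_s\|_{k-1}+\e\|Q_s\|_{k-1}&\lesssim\delta^{-1/2}m,\label{l3}\\
\|N\|_k+\sum_{|\beta|\leq k-1}\|d\partial^\beta Q\|&\lesssim\delta^{-1}m.\label{l4}
\end{align}
\end{lemma}
\begin{proof}
Since $\|u_s\|_k\leq\delta^{-1/2}m$, (\ref{int2}) gives $\|u\|_k\lesssim\tau^{1/2}m$. The bounds for $a$ and $y$ follow, because $a$ is a smooth function of the moments of $u$.

Now Proposition \ref{ell} bounds $\|Q\|_{k-1}$, $\|P\|_{k-1}$ and $\|J\nabla\partial^\beta Q\|$, $|\beta|\leq k-1$, by $Cm$. This also gives the bound for $d\partial^\beta Q$ in (\ref{l4}).

Integrating in time, with $J(s,\cdot)\lesssim J(s',\cdot)$, we get $\|J^{1/2}\partial^\beta Q\|\lesssim\e^{-1}\tau m$ for $|\beta|\leq k-1$. So (\ref{U1}) yields $\|Q\|_{k-1}^2\lesssim\e^{-1}\tau m^2$, which is the bound for $\e\ell$.

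The remaining bounds follow from $J\geq\delta$, $N=y-\e^2Q$ and $A=N\cdot\T u$.
\end{proof}

Call a word $\alpha$ \emph{principal} if it has length $k$ and contains $\partial_s$. For such a word set
$$F_\alpha=\|\partial^\alpha u_s\|+\e\|J^{1/2}\partial^\alpha Q\| .$$

\begin{lemma}\label{recover}
We have $F\lesssim\sum_\alpha F_\alpha+\gamma m$, where the sum is over principal words.
\end{lemma}
\begin{proof}
By (\ref{l1}) and (\ref{l2}), the only terms of $F$ that need attention are $\delta^{1/2}\|\partial^\beta u_s\|$ with $\beta$ a word of length $k$ in the $\Omega_i$ alone.

For the tangential part, (\ref{slow}) gives
$$\|\partial_s(\top\partial^\beta u_s)\|\lesssim\|\top\partial^\beta(AN)\|+\|u_s\|_k\lesssim\|A\|_{k-1}+\|N\|_k+\|u_s\|_k\lesssim\delta^{-1}m .$$
So $\delta^{1/2}\|\top\partial^\beta u_s\|\lesssim\tau^{1/2}m$ by (\ref{int2}).

For the normal part, write $\partial^\beta=\partial^{\beta'}\Omega_i$ and apply $\partial^{\beta'}\partial_s$ to $N\cdot\Omega_iu=0$. This gives
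$$\|N\cdot\partial^\beta u_s\|\lesssim\|u\|_k+\|N\|_{k-1}+\|N_s\|_{k-1}.$$
Since $N=y-\e^2Q$, we have $\delta^{1/2}\|N_s\|_{k-1}\lesssim\sum_\alpha F_\alpha+\gamma m$.
\end{proof}

\subsection{The Differentiated System}
Fix a principal word $\alpha$ containing $j\geq1$ letters $\partial_s$, and write $\dot f=\partial^\alpha f$. For $1\leq i\leq k$, let $\Gamma_i$ be the $i$th letter of $\alpha$, and let $Q_i$ be the derivative of $Q$ by the word $\alpha$ with that letter removed. If $\Gamma_i=\partial_s$, then $\partial_sQ_i=\dot Q$. Otherwise $\partial_sQ_i=\partial^{\alpha'}Q$, where $\alpha'$ is a principal word with $j+1$ letters $\partial_s$. Let $F^+$ be the sum of $F_{\alpha'}$ over all principal words with $j+1$ letters $\partial_s$. Thus $F^+=0$ if $j=k$.

The top order unknowns are
$$q=\top\dot Q,\qquad\psi=\dot\zeta-Q\cdot\dot y,\qquad w=\e^2\psi_s+N\cdot\dot a_s .$$
We shall constantly use
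\begin{equation}\label{sizes}
\|J^{1/2}\dot Q\|\lesssim\e^{-1}m,\quad\|\dot Q\|+\|\partial_sQ_i\|\lesssim\e^{-1}\delta^{-1/2}m,\quad\|Q_i\|\leq\ell,\quad\|d\dot u\|\lesssim\delta^{-1/2}m .
\end{equation}
The last bound holds because $\alpha$ contains $\partial_s$.

\begin{lemma}\label{system}
There is a 1-form $\vartheta$ with $\vartheta=O(\ell)$ and $d\vartheta=O(\delta^{-1}m)$ such that
\begin{align}
d\psi&=\dot Q\cdot du+\vartheta,\qquad\psi=N\cdot\dot Q+O(\ell),\qquad\int\psi y\,d\mu_0=O(\ell),\label{s1}\\
d\psi_s&=\dot Q_s\cdot du+\dot Q\cdot du_s+\sum_i\partial_sQ_i\cdot d\Gamma_iu+O(\delta^{-1/2}m),\label{s2}\\
w&=N\cdot\dot u_s+O(\tau^{1/2}m),\qquad w_s=N\cdot\T\dot u+O(\delta^{-1/2}m),\label{s3}\\
w_s&=J\Big(\dv q+2\psi-\frac3{2\pi}\int\psi\,d\mu\Big)+\sum_iN\cdot B(\Gamma_iu,Q_i)+O(\delta^{-1/2}m).\label{s4}
\end{align}
Moreover $\|\psi\|\lesssim\e^{-1}m$ and $\|w\|+\e^2\|\psi_s\|\lesssim m$.
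\end{lemma}
\begin{proof}
Apply $\partial^\alpha$ to $d\zeta=Q\cdot du$. This gives the first identity in (\ref{s1}), with
$$\vartheta=\sum_\beta\partial^{\alpha\setminus\beta}Q\cdot d\partial^\beta u-\dot y\cdot dQ,$$
where $\beta$ runs over the non-empty proper subwords of $\alpha$. The bounds for $\vartheta$ and $d\vartheta$, and (\ref{s2}), now follow from Lemma \ref{lot}. The rest of (\ref{s1}) is (\ref{low}). By (\ref{U2}) and (\ref{s1}),
$$\|\psi\|\lesssim\|J\nabla\psi\|+\|J\psi\|\lesssim\|J\dot Q\|+\ell\lesssim\e^{-1}m .$$

Since $\e^2\zeta_s=y\cdot y_s$ and $y-\e^2Q=N$, we have the exact formula
$$w=N\cdot\dot u_s+\big[\partial^\alpha(y\cdot y_s)-y\cdot\dot y_s\big]-\e^2Q_s\cdot\dot y .$$
The last two terms contain at most $k$ derivatives of $y$ in each factor. So (\ref{s3}) follows from (\ref{l1}) and (\ref{l3}). The bounds for $w$ and $\e^2\psi_s$ follow from (\ref{s3}) and (\ref{l2}).

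Next apply $\partial^\alpha$ to $\T u=B(u,Q)+\frac12PB(u,u)$:
$$N\cdot\T\dot u=J\dv\dot Q+J\dot P+\sum_iN\cdot B(\Gamma_iu,Q_i)+O\big(\ell+\|P\|_{k-1}+\|d\dot u\|\big).$$
Here $J\dv\dot Q=J\dv q+JH\,N\cdot\dot Q$, and $JH=2J+\e^2(PJ-A)$. So $JH\,N\cdot\dot Q=2J\psi+O(m)$. By (\ref{low}), $\dot P=-\frac3{2\pi}\int\psi\,d\mu+O(\delta^{-1/2}m)$. This proves (\ref{s4}).
\end{proof}

\subsection{Energy Estimate}
Define
$$E=\|w\|^2+\e^2\Big[\int(|q|^2-2\psi^2)\,d\mu+\frac3{2\pi}\Big(\int\psi\,d\mu\Big)^2\Big].$$

\begin{lemma}\label{Ecoer}
We have $\|w\|^2\leq E+C\gamma^2m^2$ and $F_\alpha^2\lesssim E+C\gamma^2m^2$.
\end{lemma}
\begin{proof}
By (\ref{s1}) and (\ref{l2}),
$$\e\|\nabla\psi-q\|_{L^2(\mu)}\lesssim\e\delta^{-1/2}\ell\lesssim\gamma m,\qquad\e\Big|\int\psi y\,d\mu_0\Big|+\e\|N\cdot\dot Q-\psi\|\lesssim\gamma m .$$
Lemma \ref{coer} and Young's inequality therefore give
$$E\geq\|w\|^2+c\,\e^2\|J^{1/2}\dot Q\|^2-C\gamma^2m^2 .$$
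The normal part of $\dot u_s$ is $w+O(\gamma m)$. For the tangential part, write $\dot u_s=\partial^\beta u_{ss}$ with $|\beta|=k-1$. By (\ref{slow}) and (\ref{l1}),
$$\|\top\dot u_s\|\lesssim\|A\|_{k-2}+\|N\|_{k-1}+\|u\|_k\lesssim\gamma m.\qedhere$$
\end{proof}

For an $\R^3$-valued function $W$ put
$$\mathcal S(W)=(\dv W)\,|q|^2-2q\cdot\nabla_qW .$$
We write $\mathrm{Err}$ for any quantity bounded by $C(\delta^{-1/2}+\e\delta^{-1})m^2$.

\begin{lemma}\label{Eid}
There is a function $\mathcal C(s)$ with $|\mathcal C|\lesssim\gamma m^2$ and $|\mathcal C(0)|\lesssim1$ such that
\begin{equation}\label{energy}
\frac d{ds}(E-2\mathcal C)=(2j+1)\,\e^2\int\mathcal S(u_s)\,d\mu+\mathrm{Err}+O(\delta^{-1}mF^+).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: the center.} By (\ref{dirac}), $\int\T\dot u\,d\mu_0=0$. By Lemma \ref{lot}, $\top\T\dot u=\top\partial^\alpha(AN)=O(\delta^{-1/2}m)$. So (\ref{s3}) gives $\int Nw_s\,d\mu_0=O(\delta^{-1/2}m)$. Since $|\dot a_s|\lesssim m$,
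$$\frac12\frac d{ds}\|w\|^2=\e^2\int\psi_sw_s\,d\mu_0+\mathrm{Err}.$$
We now insert (\ref{s4}). Its remainder contributes $\mathrm{Err}$. The terms of order zero contribute
$$\frac{\e^2}2\frac d{ds}\Big[2\int\psi^2d\mu-\frac3{2\pi}\Big(\int\psi\,d\mu\Big)^2\Big]+O(\e^2\|\psi\|^2),$$
and $\e^2\|\psi\|^2\lesssim m^2$.

\textbf{Step 2: the divergence.} We have $\e^2\int\psi_s\dv q\,d\mu=-\e^2\int\nabla_q\psi_s\,d\mu$, and we use (\ref{s2}). For any $f$ we have $J|\nabla_qf|\lesssim|df||q|$, and the same holds with a 1-form in place of $df$. So by (\ref{sizes}), the remainder in (\ref{s2}) contributes $O(\e\delta^{-1}m^2)$, and the letters $\Gamma_i\neq\partial_s$ contribute $O(\delta^{-1}mF^+)$.

What is left is
$$-\e^2\int\big[q\cdot\dot Q_s+(j+1)\,\dot Q\cdot\nabla_qu_s\big]\,d\mu .$$
Now
$$q\cdot\dot Q_s=\tfrac12\partial_s|q|^2+(N\cdot\dot Q)(N_s\cdot q),\qquad N\cdot\nabla_qu_s=-N_s\cdot q .$$
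So up to $O(m^2)$ this expression equals
\begin{equation}\label{part1}
-\frac{\e^2}2\frac d{ds}\int|q|^2d\mu+\e^2\int\Big[\frac12(\dv u_s)|q|^2-(j+1)\,q\cdot\nabla_qu_s\Big]d\mu .
\end{equation}

\textbf{Step 3: the commutators.} By the symmetry of the trilinear form,
$$\e^2\int\psi_s\,N\cdot B(\Gamma_iu,Q_i)\,d\mu_0=\e^2\int Q_i\cdot B(\Gamma_iu,\psi_sN)\,d\mu_0 .$$
When the derivative in $B$ falls on $N$, the result is $O(m^2)$. When it falls on $\psi_s$, we use (\ref{s2}) in the form $d\psi_s=\dot Q_s\cdot du+O(\e^{-1}\delta^{-1/2}m)$. Up to $\mathrm{Err}$ we obtain $\e^2\int Q_i\cdot\mathcal L_i\dot Q_s\,d\mu_0$, where
$$\mathcal L_iv=\big[(v\cdot\partial_2u)\,\partial_1\Gamma_iu-(v\cdot\partial_1u)\,\partial_2\Gamma_iu\big]\times N .$$
The matrix $\mathcal L_i$ and its time derivative are bounded. It annihilates $N$ and takes tangential values.

Put $\mathcal C=\e^2\sum_i\int Q_i\cdot\mathcal L_i\dot Q\,d\mu_0$. By (\ref{sizes}) and (\ref{l2}), $|\mathcal C|\lesssim\e\ell\,\delta^{-1/2}m\lesssim\gamma m^2$. The commutators contribute in total
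$$\mathcal C'-\e^2\sum_i\int\partial_sQ_i\cdot\mathcal L_iq\,d\mu_0+\mathrm{Err}.$$
The letters $\Gamma_i\neq\partial_s$ again give $O(\delta^{-1}mF^+)$.

Suppose $\Gamma_i=\partial_s$, and let $G_{lh}=e_l\cdot\nabla_{e_h}u_s$ in an oriented orthonormal frame. Then
$$-q\cdot\mathcal L_iq=J\big[G_{11}q_2^2+G_{22}q_1^2-(G_{12}+G_{21})q_1q_2\big]=J\big[(\dv u_s)|q|^2-q\cdot\nabla_qu_s\big].$$
There are $j$ such terms. Adding them to the last integral in (\ref{part1}) gives $(j+\frac12)\e^2\int\mathcal S(u_s)\,d\mu$. This proves (\ref{energy}).
\end{proof}

The main term in (\ref{energy}) has size $j\delta^{-1}m^2$. We now remove most of it.

\begin{lemma}\label{Mor}
Let $\mathcal K=\e^2\int w\,(\Xi\cdot\dot Q)\,d\mu_0$. Then $|\mathcal K|\lesssim\e m^2$, and
\begin{equation}\label{mora}
2\mathcal K'=\e^2\int\mathcal S(\Xi)\,d\mu-\int\Theta\,w^2d\mu_0+\mathrm{Err}.
\end{equation}
\end{lemma}
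\begin{proof}
Since $|\Xi|\lesssim J^{1/2}$, we have $\e^2\big\||\Xi||\dot Q|\big\|\lesssim\e m$. This gives the bound for $\mathcal K$. The term of $\mathcal K'$ containing $\Xi_s$ is $O(\e\delta^{-1/2}m^2)$.

For the term containing $w_s$, note that $w_s=J\dv q+O(\e^{-1}m+\delta^{-1}m)$ by (\ref{s4}) and (\ref{l4}). So this term is $\e^2\int(\dv q)(\Xi\cdot q)\,d\mu+\mathrm{Err}$. Let $q^\flat=\dot Q\cdot du$ be the 1-form dual to $q$. Integration by parts gives
$$\int(\dv q)(\Xi\cdot q)\,d\mu=\frac12\int\mathcal S(\Xi)\,d\mu-\int dq^\flat(q,\Xi)\,d\mu .$$
Since $dq^\flat=-d\vartheta$, the last integral is at most $C\|d\vartheta\|\,\big\||\Xi||q|\big\|$. After multiplication by $\e^2$ it is $O(\e\delta^{-1}m^2)$.

For the term containing $\dot Q_s$, evaluate (\ref{s2}) on $\Xi$. In the round metric, $\Xi$ has length at most $C|\Xi|/J\lesssim\delta^{-1/2}$. Therefore
$$\e^2\,\Xi\cdot\dot Q_s=\e^2\nabla_\Xi\psi_s+O(\e\delta^{-1}m)=\nabla_\Xi w+O\big((\delta^{-1/2}+\e\delta^{-1})m\big).$$
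Finally,
$$\int w\,\nabla_\Xi w\,d\mu_0=\frac12\int J^{-1}\nabla_\Xi(w^2)\,d\mu=-\frac12\int\Theta\,w^2d\mu_0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{top}]
(A) Set
$$\gamma_1=\Lambda^{-1/2}+\e^{1/2}\geq\gamma,\qquad\theta=\frac{2k+1}8,\qquad\tilde E=E-2\mathcal C-2(2j+1)\mathcal K .$$
Then $|\tilde E-E|\lesssim\gamma_1m^2$, and $|\tilde E(0)|\lesssim1$ by (\ref{I}). By (\ref{energy}) and (\ref{mora}),
$$\tilde E'=(2j+1)\Big[\e^2\int\mathcal S(u_s-\Xi)\,d\mu+\int\Theta\,w^2d\mu_0\Big]+\mathrm{Err}+O(\delta^{-1}mF^+).$$
By Lemma \ref{mult}, the first term in the bracket is $O(\delta^{-1/2}m^2)$. Using that lemma for $\Theta$, and Lemma \ref{Ecoer} for $\|w\|^2$, we obtain
$$\tilde E'\leq\theta\,\frac{(-\delta')_+}\delta\,\tilde E+C\big(\delta^{-1/2}+\gamma_1\delta^{-1}\big)m^2+C\delta^{-1}mF^+ .$$

We claim that $F_\alpha\lesssim\gamma_1^{\kappa}m$ for all principal $\alpha$, with some $\kappa>0$ depending only on $k$. We argue by downward induction on $j$. Suppose $F^+\lesssim\gamma_1^\kappa m$ with $0<\kappa\leq1$, which is trivial for $j=k$. By (\ref{quad}), the integrating factor from $s'$ to $s$ is at most $C(\delta(s')/\delta(s))^\theta$. Since $2\nu-\theta>2$, we may apply (\ref{int}) to get
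$$\tilde E\lesssim\delta^{-\theta}+\tau\big(\delta^{-1/2}+\gamma_1^\kappa\delta^{-1}\big)m^2\lesssim\gamma_1^\kappa m^2 .$$
Here we used $\delta^{-\theta}\lesssim\Lambda^{-2}m^2$. Lemma \ref{Ecoer} now gives $F_\alpha\lesssim\gamma_1^{\kappa/2}m$, and the claim follows.

By Lemma \ref{recover}, $F\leq C\gamma_1^\kappa m$. Fix $\Lambda$ large and then $\e$ small, so that $F\leq m/2$. Then $M\leq\Lambda+M/2$, so $M\leq2\Lambda$ independently of $S'$. Lemma \ref{lot} gives (A).

(B) Now $\e$ is fixed, $\delta$ is bounded below, and constants may depend on the solution. We repeat the argument with $k$ replaced successively by $k+1,k+2,\dots$, with $n=\lceil k/2\rceil+3$ and $\nu=2$. At each stage the bounds required by the product rule are supplied by the previous stage.

Up to and including Lemma \ref{Eid}, no further smallness of $\e$ is needed. Indeed, smallness was used there only in Section 2, in Lemmas \ref{coer} and \ref{Dirac}, and at the end of the proof of Proposition \ref{ell}, each time with a threshold independent of the number of derivatives.

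We do not use Lemma \ref{Mor}. The right side of (\ref{energy}) is $O(m^2)$, so $E\lesssim1+(\Lambda^{-1}+\gamma)m^2$. Since $\delta$ is bounded below, $\gamma\to0$ as $\Lambda\to\infty$. Thus $F\leq m/2$ for large $\Lambda$, and $\|u\|_k+\|Q\|_{k-1}+\|P\|_{k-1}$ is bounded for every $k$.
\end{proof}

\section{Proof of Theorem \ref{Thm}}
We need the forced version of (\ref{LS}):
\begin{equation}\label{FS}
\T(a+z)=\tilde Az+f,\qquad|z|=1,\qquad\int\tilde Az\,d\mu_0=0 .
\end{equation}
Here the constraints give
$$\tilde A=z\cdot(\T a-f)-|z_s|^2,\qquad\Big(\int z\otimes z\,d\mu_0\Big)\T a=\int(|z_s|^2+z\cdot f)\,z\,d\mu_0 .$$
So (\ref{FS}) is a smooth ordinary differential equation in $\R^3\times H^l(S^2)$ for every $l\geq2$. Near $(\bar a,\bar y)$, its solutions and their time derivatives depend in a Lipschitz way on the data and on $f$ and its time derivatives.

\begin{proof}[Proof of Theorem \ref{Thm}]
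Take the data of Appendix A, so that (\ref{I}) holds. Let $S\leq s_2$ be the supremum of the times up to which the smooth solution exists and satisfies (\ref{B}). Then $S>0$, and $S<s_2$ by Subsection \ref{geo}.

\textbf{Step 1: closing the bootstrap.} We have $\|f\|_{l-1}(s)\lesssim\|f\|_{l-1}(0)+\int_0^s\|f\|_l$. By (\ref{mono}), $\int_0^s\delta^{-\sigma}$ is $O(\delta^{1-\sigma})$ if $\sigma>1$ and is bounded if $\sigma<1$. Starting from Proposition \ref{top}(A) and integrating $k/8+2$ times, we find that $u$ and $Q$ are bounded in $\|\cdot\|_{7k/8-3}$. Since $k\geq32$, we have $7k/8-3\geq n+5$. Thus
$$\|u\|_{n+5}+\|Q\|_{n+5}\lesssim1\qquad\text{on }[0,S).$$

It follows that $u=a+z+O(\e^2)$ and $N=z+O(\e^2)$ in $\|\cdot\|_{n+5}$. By (\ref{slow}) and $\int AN\,d\mu_0=0$,
$$\T(a+z)=Az+O(\e^2),\qquad\int Az\,d\mu_0=O(\e^2)\qquad\text{in }\|\cdot\|_{n+3}.$$
Subtracting from $A$ a function $v(s)\cdot z$ with $v=O(\e^2)$, we see that $(a,z)$ solves (\ref{FS}) with $\|f\|_{n+3}\lesssim\e^2$. By (\ref{I}), its data are $O(\e^2)$-close to those of (\ref{LS}). Therefore
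\begin{equation}\label{close}
\|u-\bar u\|_{n+3}+\|N-\bar y\|_{n+3}\lesssim\e^2 .
\end{equation}
Together with Proposition \ref{ell}, this strictly improves the two norm bounds in (\ref{B}).

\textbf{Step 2: breakdown.} Suppose $\inf\delta>0$. By Proposition \ref{top}(B), $u$ extends smoothly to $s=S$, and $u(S,\cdot)$ is an embedding. Local existence and Step 1 then continue the solution and (\ref{B}) beyond $S$, which is a contradiction. So $\delta(s)\to0$ as $s\to S$, and $T_*=S/\e$ is the maximal time of existence.

By (\ref{close}) and $n\geq r+3$, the functions $u,N,J,A$ extend to $C^r$ functions on $[0,S]\times S^2$. They are $O(\e^2)$-close to $\bar u,\bar y,\bar J,\bar A$ in $C^r$. The function $\min_x\bar J$ has a simple zero at $s_*$, so $S=s_*+O(\e^2)$. By (\ref{quad}), $J$ vanishes only at $(S,x_\e)$, where $x_\e=\lim_{s\to S}x(s)=x_*+O(\e^2)$. This proves (1) and (2).

\textbf{Step 3: the singularity.} As $s\to S$ we have $\delta/(S-s)\to|J_s(S,x_\e)|$, and $\delta/J\to0$ locally uniformly away from $x_\e$. Since $H=p-\e^2A/J$ and $S-s=\e(T_*-t)$, part (3) follows.

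For (4), let $s_1\leq s<S$. By (\ref{quad}), $du$ stretches every vector at $x$ by a factor of at least $cJ\gtrsim\operatorname{dist}(x,x(s))^2$. So any curve from $x$ to $x'$ has an image of length at least $c\operatorname{dist}(x,x')^3$. On the radial graph $\Sigma$, intrinsic and Euclidean distances are comparable. Hence
$$|u(s,x)-u(s,x')|\gtrsim\operatorname{dist}(x,x')^3 ,$$
and this persists at $s=S$. Thus $u(S,\cdot)$ is injective. As $N$ is Lipschitz in $x$, the normal is uniformly $C^{1/3}$ as a function on $\Sigma$. So the limit surface is a radial graph of class $C^{1,1/3}$, with normal $N$. Away from $x_\e$, the map $u(S,\cdot)$ is a $C^r$ immersion.

At $(S,x_\e)$ we have
$$e_1\cdot YN=\lim JH=-\e^2A\neq0$$
by (\ref{adm}). Let $\xi(\lambda)$ be the integral curve of $Y$ at time $S$ with $\xi(0)=x_\e$. For small $\lambda$,
$$|N(\xi(\lambda))-N(x_\e)|\geq c_\e|\lambda| .$$
On the other hand $|Yu|=J\lesssim\lambda^2$ along this curve, so $|u(\xi(\lambda))-u(x_\e)|\lesssim|\lambda|^3$. The normal is therefore not H\"older continuous on the surface with any exponent greater than $1/3$.
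\end{proof}

\appendix
\section{Construction of the Data}
We build an approximate solution on $[0,s_*/2]$ of the form
$$u=a+(1+\e^2h)z,\qquad|z|=1,$$
with $z$ close to $\bar y$, so that $z(s,\cdot)$ is a diffeomorphism. Let $J_z$ be its Jacobian. Define
$$\mathsf Lg=\Delta g+2g-\frac3{2\pi}\int g\,d\mu_0,\qquad\mathsf L_zh=\big(\mathsf L(h\circ z^{-1})\big)\circ z,$$
where $\Delta$ is the Laplacian of the round sphere. The first variations of $H$ and $V$ at the unit sphere give $p-H=\e^2\mathsf L_zh+O(\e^4)$. By Taylor's formula in $\e^2$,
$$\T u-\e^{-2}J(p-H)N=\T(a+z)-J_z(\mathsf L_zh)\,z-\e^2\mathcal F(\e^2,z,h).$$
Here $\mathcal F$ depends smoothly on $\e^2$, on the derivatives of $(z,h)$ up to order two, and on integrals of such expressions.

Given a small smooth $f$, solve (\ref{FS}) with the data of (\ref{LS}). Then solve $\mathsf L_zh=\tilde A/J_z$, with $h\circ z^{-1}$ orthogonal to the kernel of $\mathsf L$. This is possible because the kernel consists of the harmonics of degree one, and the solvability condition is exactly $\int\tilde Az\,d\mu_0=0$. The map $f\mapsto(a,z,h)$ is locally Lipschitz in every $C^l$ norm, with a finite loss of derivatives.

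Start from $f_0=0$ and set $f_{i+1}=\e^2\mathcal F(\e^2,z_i,h_i)$, where $(a_i,z_i,h_i)$ corresponds to $f_i$. By induction, $f_i=O(\e^2)$ and $f_{i+1}-f_i=O(\e^{2i+2})$ in every $C^l$ norm. The residual of the $i$th approximation is $f_i-f_{i+1}$.

Take $L=4k$, let $u^\e$ be the $L$th approximation, and define
$$(u_0^\e,u_1^\e)=(u^\e,\e\,\partial_su^\e)|_{s=0}.$$
These data have the form stated in Theorem \ref{Thm}.

Let $u$ be the solution with data satisfying (\ref{ball}). Equation (\ref{slow}) expresses $\partial_s^{l+2}u(0)$ through lower time derivatives, at the cost of two spatial derivatives and a factor $\e^{-2}$. By induction,
$$\partial_s^l(u-u^\e)(0)=O(\e^{L-1-2l})\quad\text{in }C^{L-2l},\qquad l\leq k+3 .$$
Hence $\|u-u^\e\|_{k+3}\lesssim\e^2$ at $s=0$. At that time the center, the map $y$, the normal and the volume of $u$ therefore differ from $a_L$, $z_L$, $z_L$ and $4\pi/3$ by $O(\e^2)$ in $\|\cdot\|_{k+2}$. Since also $u^\e-\bar u=O(\e^2)$ in every $C^l$ norm, (\ref{I}) follows.

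\section{Admissible Vector Fields}
\begin{proof}[Proof of Proposition \ref{PropAdm}]
The solution of (\ref{LS}) depends continuously on $X$ in $C^3$. A first zero of $\bar J$ satisfying (\ref{adm}) persists under perturbations of $\bar J$ that are small in $C^1_sC^2_x$. Indeed, near $s_*$ the minimum over $x$ remains unique and non-degenerate, and its value has a negative derivative. The condition $\bar A\neq0$ also persists. This proves openness.

Let $X=\lambda X_0(x/\lambda)$ and $g=\T\bar a$, and work on a bounded time interval. The speed of a particle satisfies $|\bar y_s|\leq|X|+\int_0^s|g|$. As long as $\bar y$ is uniformly close to $i_0$, this gives
$$|g|\lesssim\int|\bar y_s|^2d\mu_0\lesssim\lambda^4+\Big(\int_0^s|g|\Big)^2 .$$
By continuity, the solution exists on the whole interval for small $\lambda$, and $g=O(\lambda^4)$.

Each particle solves $\T\bar y=(\bar y\cdot g-|\bar y_s|^2)\bar y-g$. Outside the support of $X$ it follows that $\bar J=1+O(\lambda^4)$. In normal coordinates, for $x$ in a fixed disc containing the support of $X_0$,
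$$\lambda^{-1}\bar y(s,\lambda x)=x+\varsigma(s)X_0(x)+O(\lambda^2)$$
in every $C^l$ norm. Hence
$$\bar J(s,\lambda x)=\det(I+\varsigma\,dX_0)+O(\lambda^2),\qquad\bar A(s,\lambda x)=-\lambda^2\big(\varsigma'(s)^2|X_0(x)|^2+O(\lambda^2)\big).$$
The persistence argument above, in the rescaled variable, gives (\ref{adm}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alinhac} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999), 97--127.
\bibitem{BKK} J. Bae, Y. Kim and B. Kwon, \emph{Delta-shock for the pressureless Euler--Poisson system}, arXiv:2407.15669.
\bibitem{Chr} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society, 2007.
\bibitem{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.
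\bibitem{KPP} G. Kamberov, F. Pedit and U. Pinkall, \emph{Bonnet pairs and isothermic surfaces}, Duke Math. J. 92 (1998), 637--644.
\bibitem{Kreiss} H.-O. Kreiss, \emph{Problems with different time scales for partial differential equations}, Comm. Pure Appl. Math. 33 (1980), 399--439.
\bibitem{LS} P. G. LeFloch and K. Smoczyk, \emph{The hyperbolic mean curvature flow}, J. Math. Pures Appl. 90 (2008), 591--614.
\bibitem{Morawetz} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.
\bibitem{Notz} T. Notz, \emph{Closed hypersurfaces driven by mean curvature and inner pressure}, Comm. Pure Appl. Math. 66 (2013), 790--819.
\bibitem{RU} H. Rubin and P. Ungar, \emph{Motion under a strong constraining force}, Comm. Pure Appl. Math. 10 (1957), 65--87.
\bibitem{Shao} C. Shao, \emph{Long time behavior of a quasilinear hyperbolic system modelling elastic membranes}, Arch. Ration. Mech. Anal., doi:10.1007/s00205-021-01730-8; arXiv:2010.10663.
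\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, arXiv:2310.08564.
\end{thebibliography}

\end{document}
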